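# Sup-norm stability implies convergence: relaxation splitting, difference schemes and viscous limits for the Euler equations with shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full one-dimensional Euler equations, and genuinely nonlinear $2\times2$ systems, with arbitrary data of small total variation. We prove that time-splitting relaxation schemes converge to the Glimm–Bressan solution, with no relation between mesh size and relaxation time, provided their values stay in a fixed small ball. The same holds for the Lax–Friedrichs scheme, other strictly dissipative schemes, and the inviscid limit of the Navier–Stokes–Fourier equations. No variation bound, compactness or trace property is assumed for the approximations.

## 1. Introduction

Gosse [Go] proves that time-splitting schemes for a stiff relaxation system converge to the entropy solution of the equilibrium equation. His equilibrium equation is scalar, and the proof rests on a total variation bound. Such schemes are mainly intended for systems
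$$u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0, \tag{1.1}$$
above all for gas dynamics. For systems, convergence of fully discrete schemes in the presence of shocks is a long-standing open problem [Br2, §3].

We work in the closed ball $B_r$ around a constant state $\bar u$. We consider three classes of smooth systems, each with an entropy pair $(\eta,q)$ satisfying $D^2\eta>0$.

* **(A)** Strictly hyperbolic $2\times2$ systems with both fields genuinely nonlinear.
* **(B)** The Euler equations in Lagrangian coordinates:
$$u=(\tau,\xi,W+\xi^2/2),\qquad f=(-\xi,p,p\xi),\qquad(\eta,q)=(-s,0).$$
Here $W(\tau,s)$ is the internal energy, $p=-W_\tau$ and $\Theta=W_s$. We assume $D^2W>0$, $\Theta>0$ and $W_{\tau\tau\tau}\ne0$. This covers every polytropic gas.
* **(C)** The same equations in Eulerian coordinates, with $\eta=-\rho s$.

If $u_0-\bar u\in L^1$ has small total variation, (1.1) has a global entropy solution $\mathcal S_tu_0$, and $\mathcal S$ is a Lipschitz semigroup [Gl, Br1].

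### Previous results

* Convergence to $\mathcal S_tu_0$ follows from variation bounds for artificial viscosity [BB], and for the Jin–Xin model and the semidiscrete upwind scheme [Bi]. For fully discrete schemes such bounds hold for special systems with straight wave curves [BJ], but can fail otherwise [BBJ]. The estimates of [BCS] assume a variation bound.
* For $2\times2$ systems, compensated compactness gives subsequential convergence of bounded approximations to some entropy solution [DP, DCL, GT]. It does not identify the limit as $\mathcal S_tu_0$.
* For the full Euler equations, bounded entropy stable approximations generate measure-valued solutions. They converge strongly while a Lipschitz solution exists [FLM].
* Small BV solutions are unique among bounded entropy solutions with the *Strong Trace Property*. See [CKV] for $2\times2$ systems, and [CFK] and its references for the full Euler equations. This property is not known for limits of schemes, and cannot be dropped for general systems [Kr]. Talamini [Ta] obtained weaker traces for $2\times2$ systems, using infinitely many entropies. Whether those suffice for uniqueness is stated as open in [Kr].
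* The physical inviscid limit to small BV solutions is known for barotropic flow [CKaV].

### The main theorem

Fix $c_0>\max_i|\lambda_i(\bar u)|$, where the $\lambda_i$ are the characteristic speeds. The relaxation system of Jin and Xin [JX] is
$$u_t+w_x=0,\qquad w_t+c_0^2u_x=(f(u)-w)/\varepsilon .$$
Put $g^\pm=\frac12(u\pm w/c_0)$ and $\mathcal M^\pm(u)=\frac12(u\pm f(u)/c_0)$. With mesh size $h$ and fixed $\nu=c_0\Delta t/h\in(0,1)$, the splitting scheme (transport, projection, relaxation) is
$$\tilde g_j^\pm=(1-\nu)g_j^{\pm,n}+\nu g_{j\mp1}^{\pm,n},\qquad u_j^{n+1}=\tilde g_j^++\tilde g_j^-,\qquad g_j^{\pm,n+1}=(1-\omega)\tilde g_j^\pm+\omega\mathcal M^\pm(u_j^{n+1}). \tag{1.2}$$
Here $\omega=1-e^{-\Delta t/\varepsilon}$ or $\omega=\Delta t/(\Delta t+\varepsilon)$, and $g^{\pm,0}=\mathcal M^\pm(u^0)$. The case $\omega=1$ is Rusanov's scheme.

Call a conservative scheme *strictly dissipative* if it has a fixed mesh ratio, consistent Lipschitz numerical flux and entropy flux with finite stencil, and
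$$\eta(u_j^{n+1})=\eta(u_j^n)-\tfrac{\Delta t}{h}(Q^n_{j+1/2}-Q^n_{j-1/2})-\mu_j^n,\qquad \mu_j^n\ge0,\qquad \mu_j^n+\mu_{j+1}^n\ge c|u_{j+1}^n-u_j^n|^2. \tag{1.3}$$

Below, schemes start from the cell averages of $u_0$. Viscous solutions start from $u_0$ mollified at scale $\ell$, and are smooth with bounded derivatives for each $\ell$.

**Theorem 1.** *For each system of class (A), (B) or (C) and each $c_0$ as above, there are $r,\delta_0>0$ with the following property. Let $u_0-\bar u\in L^1$ and $\mathrm{TV}(u_0)\le\delta_0$. Take a sequence of approximate solutions of one of these kinds:*

1. *the scheme (1.2), with $h\to0$ and $\varepsilon\to0$ at arbitrary relative rates;*
2. *a strictly dissipative scheme with $h\to0$, for instance Lax–Friedrichs with $h/\Delta t=c_0$, or Godunov with Courant number below $1/2$ if no $\lambda_i(\bar u)$ vanishes;*
3. *solutions of $u_t+f(u)_x=\ell(B(u)u_x)_x$, with $D^2\eta\,B$ positive definite and $\ell\to0$;*
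4. *in class (B), solutions of the Navier–Stokes–Fourier system (7.1), with $\ell\to0$.*

*If the approximations take values in $B_r$ for $0\le t\le T$, then they converge to $\mathcal S_tu_0$ in $L^1_{\rm loc}([0,T)\times\mathbb R)$.*

To our knowledge, this is the first theorem that deduces convergence of a conservative scheme for the full Euler equations, for general small BV data, from an amplitude bound alone. In class (A), what is new is the identification of the limit and the convergence of the whole sequence.

The amplitude bound is a hypothesis, as boundedness is in DiPerna's theorem for general $2\times2$ systems. **We do not prove it.** The radius $r$ does not depend on the data. So convergence can fail only through an overshoot of fixed size, however small the data are.

### Method and credit

We compare the approximations with a front-tracking function whose shocks are shifted, using a weighted relative entropy. This strategy is due to Chen, Krupa and Vasseur [CKV]. Lemma 5(a) is a local version of the estimate of [GKV], and the temperature weight at contacts comes from [SV]. Blowing up at a curve to obtain a half-plane problem follows [Va, Ta]. The use of potentials was suggested by [DOW].

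There are three new ingredients:

* a half-plane rigidity lemma that uses only entropies available for the full Euler equations (§3);
* a choice of intermediate scale at which oscillations of $s$ disappear (§5);
* a construction of shifts that needs no traces of the limit (§5).

## 2. A general convergence theorem

### Notation and standard facts

The genuinely nonlinear families are labelled $i=\pm$, and the contact family $i=0$. Normalize the eigenvectors by $\mathbf r_i^TD^2\eta\,\mathbf r_j=\delta_{ij}$ and $\mathbf l_i=\mathbf r_i^TD^2\eta$, with $\gamma_i=D\lambda_i\,\mathbf r_i>0$ for $i=\pm$. Put
$$\eta(u|v)=\eta(u)-\eta(v)-D\eta(v)(u-v),\qquad q(u;v)=q(u)-q(v)-D\eta(v)(f(u)-f(v)).$$
For $z=u-v=\sum z_i\mathbf r_i(v)$,
$$\eta(u|v)=\tfrac12\sum z_i^2+O(|z|^3),\qquad q(u;v)=\tfrac12\sum\lambda_i(v)z_i^2+O(|z|^3). \tag{2.1}$$
The function $\mathbf l_i(v)(f(u)-f(v))$ has linear part $\lambda_iz_i$, and its coefficient of $z_i^2$ is $\gamma_i/2$.

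We use the following facts for small $r$. The first two are classical [Br1, Da].

* **Wave curves.** The ranges $\lambda_i(B_r)$ are disjoint. An $i$-wave of strength $\alpha$ follows the flow of $\mathbf r_i$ if $\alpha\ge0$ or $i=0$. Otherwise it is a shock, with speed $\sigma=\lambda_i+\gamma_i\alpha/2+O(\alpha^2)$ and dissipation $\sigma[\eta]-[q]=\gamma_i|\alpha|^3/12+O(\alpha^4)$. For $i=\pm$, every Rankine–Hugoniot jump in $B_r$ with $\sigma\in\lambda_i(B_r)$ and nonnegative dissipation is such a shock.
* **Glimm's estimate.** When two approaching waves of strengths $\alpha,\alpha'$ interact, the total signed strength in each family changes by $O(|\alpha\alpha'|)$.
* **Uniqueness** [BG]. An entropy weak solution with $u-\bar u\in C([0,T];L^1)$ and sufficiently small total variation at all times equals $\mathcal S_tu_0$.

### Dissipative families

A sequence $u^\ell:[0,T)\times\mathbb R\to B_r$, with $\ell\to0$, is a *dissipative family* if there are locally integrable defects $e=(e_1,e_2,e_3)$, measures $\mu\ge0$, and a constant $M$ independent of $\ell$, with two properties. We omit the index $\ell$.

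First,
$$\partial_tu+\partial_x(f(u)+e_1)=0,\qquad \partial_t(\eta(u)+e_2)+\partial_x(q(u)+e_3)=-\mu \tag{2.2}$$
hold weakly, with initial densities converging in $L^1_{\rm loc}$ to $u_0$ and $\eta(u_0)$.

Second, for each square $S=I\times J$ of side $\ell$,
$$\mu(S)\le M\ell,\qquad \frac1{\ell^2}\iint_S\big(|e|+|u-u_J(t)|\big)\le M\Big(\frac{\mu(MS)}{\ell}\Big)^{1/2}. \tag{2.3}$$
Here $u_J(t)$ is the spatial mean over $J$, and $MS$ is the concentric square of side $M\ell$, intersected with $\{t\ge0\}$. Squares for which $MS$ reaches $t=T$ are exempt, since we work on compact subsets of $[0,T)\times\mathbb R$.

**Theorem 2.** *In classes (A), (B) and (C) there are $r,\delta_0>0$, depending only on the system, such that every dissipative family with $u_0-\bar u\in L^1$ and $\mathrm{TV}(u_0)\le\delta_0$ converges to $\mathcal S_tu_0$ in $L^1_{\rm loc}$.*

Section 7 shows that Theorem 2 implies Theorem 1.

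### Reductions

Testing the first equation of (2.2) with a bump function on $J$ shows that (2.3) also bounds the space-time mean oscillation of $u$ on $S$.

Average (2.2) with a smooth probability kernel on $(t,x)+[0,\ell]^2$. Call the averages $u$ and $\mu$ again, and put the commutators into $e$. The commutators and $\ell$ times their derivatives are bounded by the mean oscillation. So, with a larger $M$, we obtain a smooth $B_r$-valued solution of (2.2) with
$$|e|+\ell\mu\le M,\qquad |e|+\ell|e_x|+\ell|u_x|\le Md\quad\text{for }t\ge M\ell, \tag{2.4}$$
where
$$d(t,x)^2=\ell^{-1}\mu\big(\text{square of side }M\ell\text{ centred at }(t,x)\big).$$
Every weak* limit of its initial densities has the form $(u_0,\eta_0)$ with $\eta_0\le\eta(u_0)$. We call a sequence with these properties a *smooth family*.

Testing the entropy equation shows that $\mu$ is bounded on compact sets, uniformly in $\ell$. Hence $e\to0$ in $L^2_{\rm loc}$, and the smoothing changes $u$ by $o(1)$ in $L^1_{\rm loc}$.

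**Proposition 3.** *In classes (A) and (B), for suitable $r$ and $\delta_0$, every smooth family with data as in Theorem 2 has a subsequence converging in $L^1_{\rm loc}$ to a function $u$ with $\mathrm{TV}(u(t))\le C\,\mathrm{TV}(u_0)$ for a.e. $t$. The constant $C$ depends only on the system.*

*Proof of Theorem 2 from Proposition 3.* We first extend the proposition to class (C). Write the mass equation as $\rho_t+j_x=0$, with the defect included in $j$. Define $y$ by $y_x=\rho$, $y_t=-j$ and $y(0,0)=0$. The maps $(t,x)\mapsto(t,y)$ are uniformly bi-Lipschitz. They transform a law $A_t+B_x=m$ into
$$(A/\rho)_t+(B-Aj/\rho)_y=m/\rho .$$
Apply this to $(A,B)=(1,0)$ and to the momentum, energy and entropy laws. The result is a smooth family of class (B), because the new defects are smooth functions of $(u,e)$ that vanish at $e=0$. Along a subsequence the coordinate maps converge locally uniformly. So the initial condition passes to the new coordinates, and strong convergence and the variation bound pass back.

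In all three classes the limit is therefore an entropy solution with small variation. By the equation it is Lipschitz in time with values in $L^1$. By uniqueness it is $\mathcal S_tu_0$, so the whole sequence converges. ∎

Sections 3–6 prove Proposition 3 and concern only classes (A) and (B).

## 3. Rigidity in a half-plane

Let $\mathcal A$ be the space of entropy pairs $(E,Q)$ spanned by the constant pairs, the components of $(u,f)$, and $(\eta,q)$. We denote a pair by $E$. Fix $\sigma\in\lambda_-(B_r)\cup\lambda_+(B_r)$ and put $F_E=Q-\sigma E$.

Let $u_k(t,y)$ be smooth $B_r$-valued functions whose domains exhaust $\Pi=\{y>0\}$. We say that $E$ is *conserved with boundary flux* $\Phi(E)\in\mathbb R$ if there are $C^1$ functions $G_k$ such that:

* $\partial_yG_k$ is uniformly bounded;
* $G_k\to G_E$ locally uniformly in $\Pi$, and $|G_E|\le\mathrm{const}\cdot y$;
* on each compact rectangle in $\Pi$,
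$$|\partial_yG_k-E(u_k)|+|\partial_tG_k+F_E(u_k)-\Phi(E)|\le\omega_k(t),\qquad\|\omega_k\|_{L^1}\to0. \tag{3.1}$$

The error in (3.1) is uniform in $y$, so it can be integrated along curves. This information is absent for a general weak solution.

**Lemma 4.** *Let $r$ be small, depending only on the system. Suppose every $E\in\mathcal A$ is conserved. In class (B), suppose also that $s(u_k)$ converges in $L^1_{\rm loc}$ to a constant $s_*$, and that the pair $((s-s_*)^2,0)$ is conserved with $\Phi=0$ and $G=0$. Then there is $v\in B_r$ with $\Phi(E)=F_E(v)$ for all $E\in\mathcal A$.*

*Proof.* Pass to a subsequence such that $g(u_k)$ has a weak* limit $\overline g$ for every continuous $g$. Along suitable $T_n\to\infty$, the formula
$$\langle g\rangle=\lim_n\frac1{T_n}\int_0^{T_n}\!\!\int_0^12(1-y)\,\overline g\,dy\,dt$$
defines a probability measure on $B_r$. For conserved $E$ we have $\partial_yG_E=\overline E$ and $\partial_tG_E=\Phi(E)-\overline{F_E}$. Hence
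$$\langle F_E\rangle=\Phi(E),\qquad\langle E\rangle=\lim_n\frac2{T_n}\int_0^{T_n}\!\!\int_0^1G_E. \tag{3.2}$$
It suffices to show that this measure is a Dirac mass.

**Step 1: a barrier principle.** Let $E$ be conserved. Call a number $p$ *separated* if $F_E-\Phi(E)$ is strictly negative on all of $\{u\in B_r:E(u)=p\}$, or strictly positive on all of it. We claim:

(a) If $p$ is separated, then $(\langle E\rangle-p)(G_E-py)\ge0$ for $0<y\le1$ and all large $t$.

(b) The number $\langle E\rangle$ is not separated.

Replacing $(E,p)$ by $(-E,-p)$ if needed, assume $F_E<\Phi(E)$ on the level set. By compactness, if $b$ is a large positive multiple of $E-p$, then
$$\Phi(E)-F_E+b\,(E-p)\ge c_1>0\quad\text{on }B_r.$$
Put $G=G_E-py$, so that $|G|\le C_1y$. Solve $y'=b(u_k(t,y))$ through a given point of $\Pi$, use (3.1), and let $k\to\infty$. We obtain a Lipschitz curve through that point along which $G$ increases at rate at least $c_1$. The curve extends in both time directions until it meets $y=0$.

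Suppose $G(t_0,y_0)>0>G(t_1,y_1)$, with $y_0,y_1\le1$ and $t_1-t_0>C_1/c_1$. On the forward curve from $(t_0,y_0)$ we have $G>c_1(t-t_0)$. So it never meets $y=0$, and it has $y>1$ at time $t_1$. Likewise $G<0$ on the backward curve from $(t_1,y_1)$, which has $y>1$ at time $t_0$. The two curves must cross. This is impossible, because $G$ has opposite signs on them.

Thus $G$ has one sign on $0<y\le1$ for all large $t$. By (3.2), this proves (a).

If $p=\langle E\rangle$ were separated, nearby numbers would be too. Applying (a) on both sides of $p$ gives $G\to0$ uniformly on $0<y\le1$ as $t\to\infty$. This contradicts the growth of $G$ along the curve from $(t,1/2)$, whose speed is bounded. This proves (b).

**Step 2: the test entropies.** Put $v=\langle u\rangle$, $z=u-v$ and $m=\langle|z|^2\rangle$. Suppose $m>0$. In class (B) put $\zeta=s-s_*$, which vanishes almost everywhere for $\langle\cdot\rangle$. Since $Ds\,\mathbf r_\pm=0$, Taylor expansion and averaging give $s_*-s(v)=O(m)$, and
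$$\zeta=(Ds\,\mathbf r_0)z_0+O(|z|^2+m),\qquad Ds\,\mathbf r_0\ne0.$$
In particular $\langle|z_0||z|\rangle\le Crm$. In class (A), omit all terms containing $z_0$ or $\zeta$.

Let $\{i,j\}=\{-,+\}$, let $\varsigma=\pm1$, and let $\theta>0$ be small. Consider the conserved pair
$$E=z_i+\beta\,\eta(u|v)+\frac{\varsigma}{\theta^2\lambda_i(v)}\zeta^2,\qquad Q=\mathbf l_i(v)(f(u)-f(v))+\beta\,q(u;v),$$
and put $Z=Q-\lambda_i(v)E$. By (2.1), $\beta$ contributes $\beta(\lambda_j-\lambda_i)/2$ to the coefficient of $z_j^2$ in $Z$. We can therefore choose $\beta$, bounded independently of $\theta$, so that
$$Z=\tfrac12\gamma_iz_i^2+c_{ij}z_iz_j-2\varsigma\theta z_j^2-\varsigma\theta^{-2}\zeta^2+O(|z_0||z|+|z|^3), \tag{3.3}$$
with a bounded constant $c_{ij}$. Both $|\langle E\rangle|$ and $|\Phi(E)|$ are at most $Cm$, with $C$ independent of $\theta$.

For any fixed $N$, and $r$ small in terms of $\theta$ and $N$, we claim that for all $u\in B_r$,
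$$|E(u)|\le Nm\quad\Longrightarrow\quad\varsigma Z(u)\le\theta m. \tag{3.4}$$
Write $\mathcal R$ for terms bounded by $C_{\theta,N}\,r(|z|^2+m)$. The hypothesis gives $|z_i|\le C_{\theta,N}(|z|^2+m)$, so $|z_i||z|=\mathcal R$. Therefore, for small $\theta$,
$$\varsigma Z\le-2\theta z_j^2-c\theta^{-2}z_0^2+C|z_0|(|z_j|+|z_0|)+\mathcal R\le-c\theta|z|^2+\mathcal R,$$
and (3.4) follows.

Take $\varsigma=1$. By (b), some state has $E=\langle E\rangle$ and $F_E\ge\langle F_E\rangle$, hence $Z\ge\langle Z\rangle$. By (3.4), $\langle Z\rangle\le\theta m$. Averaging (3.3) now gives
$$\langle z_i^2\rangle\le C|\langle z_-z_+\rangle|+C(\theta+r)m,\qquad i=\pm. \tag{3.5}$$

**Step 3: the cross term.** Choose $i\in\{-,+\}$ with $|\lambda_i(v)-\sigma|\ge c$, and let $\iota$ be the sign of $\lambda_i(v)-\sigma$. For each $\varsigma$, put $p=-\varsigma\iota Nm$. Since $F_E=(\lambda_i-\sigma)E+Z$, (3.4) gives
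$$\varsigma F_E\le(1-cN)m<\varsigma\Phi(E)\quad\text{on }\{E=p\},$$
for a large $N$ depending only on the system. So $p$ is separated, and $\langle E\rangle-p$ has sign $\varsigma\iota$. By (a), $\varsigma\iota\,G_E\ge-Nm$ for $y\le1$ and large $t$.

Write $G_i=G_{z_i}$. Since $G_E=G_i+\beta G_{\eta(\cdot|v)}$ and $G_{\eta(\cdot|v)}\ge0$, the two choices of $\varsigma$ give
$$|G_i|\le CG_{\eta(\cdot|v)}+Nm .$$
By (3.2), the long-time average of $\int_0^1|G_i|\,dy$ is at most $Cm$.

The approximate potentials satisfy the distributional identity
$$\partial_y(G_i\partial_tG_j)-\partial_t(G_i\partial_yG_j)=\partial_yG_i\,\partial_tG_j-\partial_tG_i\,\partial_yG_j .$$
Pass to the limit, using uniform convergence on the left and (3.1) on the right. Then average with weight $2(1-y)$. Since $G_i=0$ at $y=0$ and $\langle z\rangle=0$,
$$\langle z_jF_{z_i}-z_iF_{z_j}\rangle=\lim_n\frac2{T_n}\int_0^{T_n}\!\!\int_0^1G_i\,\partial_tG_j .$$
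The left side is $(\lambda_i-\lambda_j)\langle z_iz_j\rangle+O(rm)$. The right side is $O(rm)$, because $|\partial_tG_j|\le Cr$. Thus $|\langle z_-z_+\rangle|\le Crm$.

With (3.5), this gives $m\le C(\theta+r)m$. Choosing $\theta$ small and then $r$ small yields a contradiction. ∎

## 4. Inequalities for a single wave

For a wave joining $u_L,u_R\in B_r$ and weights $a_L,a_R>0$, put
$$D(u_-,u_+,\sigma)=a_RF(u_+;u_R)-a_LF(u_-;u_L),\qquad F(u;v)=q(u;v)-\sigma\eta(u|v).$$
Given $\kappa_0<\kappa_1$, call the weights *adapted* in the following cases:

* for a $-$ wave, $a_L/a_R=1+k|u_R-u_L|$ with $\kappa_0\le k\le\kappa_1$;
* for a $+$ wave, the same holds for $a_R/a_L$;
* for a contact, $a_L/a_R=\Theta(u_L)/\Theta(u_R)$.

**Lemma 5.** *There is $\kappa_0$ such that, for any $\kappa_1$ and all sufficiently small $r$, adapted weights satisfy the following for all states in $B_r$.*

(a) *For an $i$-shock, $D(u_-,u_+,\sigma)\le0$ whenever $(u_-,u_+,\sigma)$ is an $i$-shock, and whenever $u_-=u_+$ and $\sigma=\lambda_i(u_-)$.*

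(b) *For an $i$-rarefaction, $D(u,u,\lambda_i(u_L))\le Ca_L|u_R-u_L|^2$.*

(c) *For a contact, $D(u,u,0)=0$.*

*Proof.* For (c), direct computation gives
$$\Theta(v)\,q(u;v)=(p(u)-p(v))(\xi(u)-\xi(v)),$$
and $p,\xi$ are continuous across a contact.

For (a) and (b), reflection in $x$ reduces us to $i=-$. In (b) the reflection replaces $\lambda_i(u_L)$ by $\lambda_i(u_R)$, which changes $D$ only by $O(a_L|u_R-u_L|^2)$.

Let $\alpha>0$ be the absolute strength of the wave. Normalize $a_R=1$ and $a_L=1+k\alpha$, which changes $k$ by a bounded factor. Evaluate $\lambda,\gamma,\mathbf r,\mathbf l$ of the $-$ family at $u_L$. Write $z=u_--u_L$, with component $z_1$ along $\mathbf r$ and remaining components $z'$. The form
$$\mathcal B(z')=\tfrac12\sum_{j\ne-}(\lambda_j-\lambda)z_j^2$$
is positive definite.

We use the identity
$$D_vF(u;v)\,\dot v=-\dot v^TD^2\eta(v)\,[f(u)-f(v)-\sigma(u-v)]. \tag{4.1}$$

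For (b), it gives
$$D=-\alpha\big[\mathbf l(f(u)-f(u_L)-\lambda z)+kF(u;u_L)\big]+O(\alpha^2).$$
The bracket is at least $\frac\gamma2z_1^2-C|z||z'|+k\mathcal B(z')-C_k|z|^3$. This is nonnegative for $\kappa_0$ large and $r$ small.

For (a), let $\beta\ge0$ be the absolute strength of $(u_-,u_+)$, and put $\varrho=|z|+\alpha+\beta$. Then $D$ is smooth in $(z,\alpha,\beta)$. The dissipation formula and (2.1) give
$$F(u_+;u_R)-F(u_-;u_R)=-\tfrac\gamma{12}\beta^3+O(\beta^3\varrho),\qquad F(u_-;u_L)=\mathcal B(z')+O(\varrho^3).$$

Integrate (4.1) along the shock curve $v(t)=u_L-t\mathbf r+O(t^2)$, $0\le t\le\alpha$. The integrand has no linear part. When $z'=0$, its quadratic part is $\frac\gamma2(\beta-z_1-t)(z_1+t)$. Hence
$$F(u_-;u_R)-F(u_-;u_L)=\frac\gamma2\int_0^\alpha(\beta-z_1-t)(z_1+t)\,dt+\alpha\,z'\!\cdot\mathcal L+O(\alpha\varrho^3),$$
where $\mathcal L$ is linear in $(z,\alpha,\beta)$ and independent of $k$. Adding these expansions, $D=D_3+R$ with
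$$D_3=-\frac\gamma{24}(\beta-\alpha)^2(2\beta+\alpha)-\frac\gamma2\alpha\Big(z_1+\frac{\alpha-\beta}2\Big)^2+\alpha\,z'\!\cdot\mathcal L-k\alpha\mathcal B(z')$$
and $|R|\le C_k(\alpha\varrho^3+\beta^3\varrho)$.

On the line $z=0$, $\beta=\alpha$, we have $u_-=u_L$ and $u_+=u_R$. So $D$ and its gradient vanish there. The same then holds for its leading Taylor polynomial $D_3$, and for $R$. Put $\Delta=|z|+|\beta-\alpha|$. It follows that $|\mathcal L|\le C\Delta$, and for $\kappa_0$ large,
$$D_3\le-c\,(\alpha\Delta^2+|\beta-\alpha|^3).$$

If $\Delta\le\alpha$, Taylor's formula from that line gives $|R|\le C_k\alpha^2\Delta^2$. If $\Delta\ge\alpha$, then $\varrho\le C\Delta$. In both cases
$$|R|\le C_k\,r\,(\alpha\Delta^2+|\beta-\alpha|^3).$$
So $D\le0$ for small $r$. ∎

## 5. Relative entropy across a front

Take a smooth family. Pass to a subsequence such that $g(u^\ell)$ has a weak* limit $\overline{g(u)}$ for every continuous $g$. For every constant $v$,
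$$\partial_t\overline{\eta(u|v)}+\partial_x\overline{q(u;v)}\le0, \tag{5.1}$$
with initial value at most $\eta(u_0|v)$.

**Proposition 6.** *Take a wave $(u_L,u_R)$ with adapted weights, and a point $(t_0,x_0)$. There is a Lipschitz curve $X$ starting at that point with the following property. Let $(a,v)=(a_L,u_L)$ to its left and $(a,v)=(a_R,u_R)$ to its right. Then, in distributions on $t>t_0$,*
$$\partial_t\big(a\,\overline{\eta(u|v)}\big)+\partial_x\big(a\,\overline{q(u;v)}\big)\le b\,\delta_{x=X(t)}. \tag{5.2}$$

* *For an $i$-shock, $X'\in\lambda_i(B_r)$ and $b=0$.*
* *For an $i$-rarefaction, $X'=\lambda_i(u_L)$ and $b=Ca_L|u_R-u_L|^2$.*
* *For a contact, $X'=0$ and $b=0$.*

*Proof.* For rarefactions and contacts, let $\chi(x-X(t))$ increase smoothly from $0$ to $1$. Multiply (5.1) for $u_L$ by $a_L(1-\chi)$, and (5.1) for $u_R$ by $a_R\chi$. The sum has source at most $\chi'\,\overline{D(u,u,X')}$. Apply Lemma 5 and let $\chi$ tend to a step function.

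Now consider an $i$-shock. In the rest of this proof, constants may depend on $M$ and the weights. Solve
$$X_\ell'=\lambda_i(u^\ell(t,X_\ell)),\qquad X_\ell(t_0)=x_0,$$
and let $X$ be a locally uniform limit of a subsequence.

In Steps 1–4 we measure time and space in units of $\ell$. Thus $\ell=1$ in (2.4), and we write $X$ for $X_\ell$. For $E\in\mathcal A$, let $A_E$ and $B_E$ be its density and flux in (2.2), defects included. The flux through the translated curve $X+y$ is
$$\phi_E(t,y)=(B_E-X'A_E)(t,X(t)+y).$$
For $R>0$ put
$$P(t)=a_R\,\phi_{\eta(\cdot|u_R)}(t,R)-a_L\,\phi_{\eta(\cdot|u_L)}(t,-R).$$
These functions are bounded. We show that, for suitable $R$, the mean of $P$ is almost nonpositive on most time intervals.

**Step 1: choosing the scales.** Let $g(t)$ list $X'(t)$ and the fluxes $\phi_E(t,\pm R)$ for a basis of $\mathcal A$. For a power of two $L$, let $g_L$ be the function obtained by averaging $g$ over dyadic intervals of length $L$.

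Suppose $L\ge R\ge1/\delta$. Call a dyadic interval $J$ of length $L^4$ *$\delta$-good* if
$$\mu\{t\in J,\ R/2\le|x-X(t)|\le|J|\}\le\delta^2|J|,\qquad\int_J|g_L-g_{L^4}|\le\delta|J|. \tag{5.3}$$

Fix a compact subinterval of $(t_0,T)$ in the original variables. Its length is now $O(1/\ell)$, and so is the dissipation within distance $1/\ell$ of the curve.

Let $N=\lceil\delta^{-3}\rceil$. Take a power of two $L_0\ge2/\delta$ and set $L_{n+1}=L_n^4$. Consider the $N$ disjoint strips
$$L_n/2\le|x-X|\le L_{n+N},\qquad n=0,\ N+1,\ \dots,\ (N-1)(N+1).$$
For small $\ell$, one of them carries dissipation at most $C/(N\ell)$. For that strip put $R=L_n$. This fixes $g$.

The differences $g_{L_m}-g_{L_{m+1}}$ are orthogonal in $L^2$. So for some $m$ with $n\le m<n+N$, the squared norm of the difference is at most $C/(N\ell)$. Put $L=L_m$.

By Chebyshev's inequality, the intervals that are not $\delta$-good have total length at most $C\delta/\ell$. Moreover $R$ and $L$ are bounded in terms of $\delta$ alone.

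Steps 2–4 prove the following.

> **Claim.** For each $\theta>0$ and all sufficiently small $\delta$, the mean of $P$ on every $\delta$-good interval is at most $\theta$.

Suppose instead that the mean exceeds $\theta$ on a sequence of good intervals with $\delta\to0$. Translate each so that $J$ is centred at $0$ and $X(0)=0$. Along a subsequence, the means over $J$ of $X'$ and $\phi_E(\cdot,\pm R)$ converge to limits $\sigma\in\lambda_i(B_r)$ and $\Phi^\pm(E)$.

On $\Omega=\{|t|\le|J|/4,\ R\le x-X(t)\le|J|/2\}$, the definition of $d$ and (5.3) give
$$\iint_\Omega(\mu+d^2)+\int\sup_{x:(t,x)\in\Omega}d^2\,dt\le C\delta^2|J|,\qquad\text{hence}\qquad\iint_\Omega d\le C\delta|J|^{3/2}. \tag{5.4}$$

**Step 2: in class (B), $s$ is nearly constant.** The function $\tilde s=s(u)-e_2$ satisfies
$$\tilde s_t-(e_3)_x=\mu,\qquad|\tilde s-s(u)|+|\tilde s_x|+|e_3|\le Cd. \tag{5.5}$$
Here $X'$ has one sign and is bounded away from zero. So there is a bounded constant $s_J$ such that $\phi=\phi_{s-s_J}(\cdot,R)$ has mean zero on $J$. By (5.3), $\int_J|\phi_L|\le C\delta|J|$.

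Let $\Omega'=\{|t|\le c|J|,\ R\le x-X(t)\le c|J|\}$ with $c$ small, and take $(t,x)\in\Omega'$. Integrate (5.5) over the part of the strip $\Sigma_x=\mathbb R\times[x,x+L^2]$ between time $t$ and the curve $X+R$. This region lies in $\Omega$. Let $I_x$ be the time interval in which the curve crosses the strip, and put $n(x)=\int 1_\Omega|e_3(t',x)|\,dt'$. We obtain
$$\Big|\int_x^{x+L^2}(\tilde s-s_J)(t,x')\,dx'\Big|\le CL+\int_{I_x}|\phi_L|+n(x)+n(x+L^2)+\mu(\Omega\cap\Sigma_x).$$

Divide by $L^2=|J|^{1/2}$ and integrate over $\Omega'$. By (5.4) and $1/L\le\delta$, the right side contributes at most $C\delta|J|^2$. Also, $\tilde s$ differs from its moving average over $[x,x+L^2]$ by at most $CL^2\iint_\Omega d\le C\delta|J|^2$ in $L^1(\Omega')$. Thus
$$\iint_{\Omega'}|s(u)-s_J|\le C\delta|J|^2. \tag{5.6}$$

**Step 3: passing to the half-plane.** Put $\Lambda=\delta^{1/4}|J|$ and use the coordinates $(t/\Lambda,(x-\sigma t)/\Lambda)$. By (5.3), the integral of $g-g_{L^4}$ over any subinterval of $J$ is $O(\delta|J|+L)=o(\Lambda)$. So the curve $X+R$ converges locally uniformly to the boundary of $\Pi$, and the sets $\Omega'$ exhaust $\Pi$.

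For $E\in\mathcal A$ define
$$G=\frac1\Lambda\Big[\int_{X(t)+R}^xA_E\,dx'-\int_0^t\big(\phi_E(t',R)-\Phi^+(E)\big)dt'\Big].$$
Differentiating and using (2.2) gives (3.1) in the new coordinates, with error
$$\omega=C\sup_xd+C\int(\mu+d^2)\,dx,$$
taken over time slices of $\Omega$. By (5.4), its $L^1$ norm in the new time variable is at most $C\delta|J|/\Lambda\to0$.

The functions $G$ are therefore equicontinuous, and their boundary values tend to zero locally uniformly. Along a subsequence, $E$ is conserved with boundary flux $\Phi^+(E)$.

In class (B), let $s_J\to s_*$ along a subsequence. Since $\delta|J|^2/\Lambda^2\to0$, (5.6) gives $s(u)\to s_*$ in $L^1_{\rm loc}(\Pi)$. By (5.5),
$$\partial_t(\tilde s-s_*)^2-\partial_x\big(2(\tilde s-s_*)e_3\big)=O(\mu+d^2).$$
The same construction, with $\Phi=0$, gives potentials satisfying (3.1) for $(s-s_*)^2$. Their gradients tend to zero in $L^1_{\rm loc}$, so after subtracting constants they converge to $0$.

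Lemma 4 now gives $u_+\in B_r$ with $\Phi^+(E)=F_E(u_+)$ for all $E\in\mathcal A$. Steps 2 and 3 did not use the sign of $\mu$. So the reflection $(t,x)\mapsto(-t,-x)$ gives $u_-\in B_r$ with $\Phi^-(E)=F_E(u_-)$.

**Step 4: the inner layer.** Integrate (2.2) over $\mathcal N=\{t\in J,\ |x-X|\le R\}$ and divide by $|J|$. Since $R/|J|\to0$,
$$f(u_+)-f(u_-)=\sigma(u_+-u_-),\qquad F_\eta(u_-)-F_\eta(u_+)=\lim\mu(\mathcal N)/|J|\ge0 .$$

If $u_-\ne u_+$, these states form an $i$-shock. The mean of $P$ then tends to $D(u_-,u_+,\sigma)$, which is nonpositive by Lemma 5(a).

If $u_-=u_+$, then $\mu(\mathcal N)=o(|J|)$. Hence the mean fluxes through $X\pm R$ differ by $o(1)$ from those through $X$, and the mean of $d(t,X(t))$ tends to zero. By the choice of $X'$ and Lemma 5(a), on the curve we have
$$a_R\,\phi_{\eta(\cdot|u_R)}(t,0)-a_L\,\phi_{\eta(\cdot|u_L)}(t,0)=D(u,u,\lambda_i(u))+O(d)\le Cd .$$
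So the mean of $P$ is at most $o(1)$.

Both cases contradict our assumption, and the Claim follows.

**Step 5: conclusion.** Return to the original variables and take a test function $\psi\ge0$ supported in $t>t_0$. Test the relative entropy balance for $u_L$ with $a_L\psi$ on $x<X_\ell-R\ell$, and that for $u_R$ with $a_R\psi$ on $x>X_\ell+R\ell$. Discard the dissipation. For fixed $\delta$ we have $R\ell\to0$, so
$$-\iint a\big(\psi_t\,\overline{\eta(u|v)}+\psi_x\,\overline{q(u;v)}\big)\le\limsup_{\ell\to0}\int\psi(t,X_\ell(t))P(t)\,dt .$$
The intervals $J$ have length $L^4\ell\to0$ in these variables. By Step 1 and the Claim, the right side is at most $C_\psi(\theta+\delta)$. Let $\delta\to0$ and then $\theta\to0$. ∎

## 6. Proof of Proposition 3

Fix $\delta>0$ and an integer $K$. Choose a step function $v_0$, equal to $\bar u$ near $\pm\infty$, with $\mathrm{TV}(v_0)\le\mathrm{TV}(u_0)$ and $\|v_0-u_0\|^2_{L^2}\le\delta$.

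### Construction of the comparison function

The function $v(t,x)$ is described by a finite ordered list of fronts. Each front has a position, a family, a signed strength $\alpha$ and a generation $g$. The values of $v$ are obtained from the leftmost state $\bar u$ by following the wave curves.

Initially, solve the Riemann problems of $v_0$ and give all fronts generation $0$. Whenever a rarefaction has strength $\alpha>2\delta$, split it into $\lceil\alpha/\delta\rceil$ equal fronts of the same generation.

Define the weight
$$a(t,x)=\Theta(v)\exp\Big(\kappa\sum_{-\text{ fronts right of }x}|\alpha|+\kappa\sum_{+\text{ fronts left of }x}|\alpha|\Big),$$
with $\Theta\equiv1$ in class (A). Choose $\kappa$ large in terms of $\kappa_0$, and $\kappa_1=C\kappa$. Then choose $r$ as in Lemmas 4 and 5, and finally $\delta_0$ small. While the total strength is at most $C\delta_0$, we have $v\in B_r$ and $c\le a\le C$, and the weights at every front are adapted.

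Move each front along the curve given by Proposition 6. Two fronts *approach* if the left one has the higher family, or if they have the same family $\pm$ and at least one is a shock. Adjacent fronts that do not approach keep their order. If they start together they separate at once, except for coincident contacts, which act as one contact in (5.2).

When two adjacent approaching fronts meet, replace them by the solution of their Riemann problem, with the following rules.

* An outgoing front of an incoming family continues the incoming front. If both incoming fronts have that family, it continues one of least generation.
* Every other outgoing front is new, with generation $\max(g,g')+1$.
* Fronts of generation $K+1$ are deleted at once. All other strengths are kept, and the states are recomputed.

Simultaneous meetings are processed one pair at a time. Afterwards all curves are restarted.

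### Bounds on the fronts

Put
$$V=\sum2^g|\alpha|,\qquad\mathcal Q=\sum_{\text{approaching pairs}}2^{g+g'}|\alpha\alpha'| .$$
At an interaction, Glimm's estimate gives
$$\Delta V\le C\,2^{g+g'}|\alpha\alpha'|,\qquad\Delta\mathcal Q\le-(1-CV)\,2^{g+g'}|\alpha\alpha'| .$$
So for $C_0$ large and $\delta_0$ small, $V+C_0\mathcal Q$ decreases by at least $|\alpha\alpha'|$. It is unchanged by splitting, and decreases by at least $2^K|\alpha|$ at a deletion. Therefore
$$V\le C\,\mathrm{TV}(u_0),\qquad\sum_{\text{interactions}}|\alpha\alpha'|\le C\delta_0,\qquad\sum_{\text{deleted}}|\alpha|\le C2^{-K}. \tag{6.1}$$

There are finitely many interactions. To see this, consider the sum of $(\alpha-\delta)^+$ over rarefactions. An interaction increases it by at most $C|\alpha\alpha'|$. A splitting decreases it by at least $\alpha/2$ and adds at most $\alpha/\delta$ fronts. So splitting adds at most $C/\delta$ fronts in total.

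Each pair of fronts interacts at most once, since they either cross permanently or merge. Apart from splitting, fronts of generation $g+1$ arise only from pairs of generation at most $g$. By induction on $g\le K$, the total numbers of fronts and interactions are finite. Thus $v$ is defined on $[0,T)$.

### The relative entropy estimate

Choose $\hat\lambda$ with $|q(u;v)|\le\hat\lambda\,\eta(u|v)$ on $B_r\times B_r$. For $A>0$ put
$$\mathcal E(t)=\int_{|x|<A-\hat\lambda t}a\,\overline{\eta(u|v)}\,dx .$$
Between interaction times, (5.1) and (5.2) give
$$\mathcal E'\le C\sum_{\text{rarefactions}}\alpha^2\le C\delta$$
in distributions. By (5.1), for each constant $w$ the function $\overline{\eta(u|w)}$ has one-sided weak limits in time and can only jump downwards. So at an interaction time we need only account for the changes in $a$ and $v$.

An interaction leaves $v$ unchanged almost everywhere and multiplies $a$ by at most $e^{C|\alpha\alpha'|}$. A deletion does not increase the exponential factor in $a$. It changes $v$ by at most $C|\alpha|$ in the sup norm, because a wave of strength $\alpha''$ maps left states to right states with Lipschitz constant $1+C|\alpha''|$. Hence a deletion increases $\mathcal E$ by at most $CA|\alpha|$.

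Since $\mathcal E(0+)\le C\delta$, (6.1) yields, for a.e. $t$,
$$\int_{|x|<A-\hat\lambda t}\overline{|u-v|^2}\,dx\le C\big(\delta(1+t)+A2^{-K}\big).$$
The integrand equals $\overline{|u|^2}-|\overline{u}|^2+|\overline{u}-v|^2$, where $\overline u$ here denotes the weak limit of $u^\ell$.

Let $\delta\to0$ and $K\to\infty$. The variance $\overline{|u|^2}-|\overline u|^2$ vanishes, so $u^\ell$ converges strongly. For a.e. $t$, its limit is an $L^2_{\rm loc}$ limit of functions with variation at most $C\,\mathrm{TV}(u_0)$. Lower semicontinuity of the variation proves Proposition 3. ∎

## 7. Proof of Theorem 1

We check that each approximation is a dissipative family.

For schemes, interpolate densities as constant in $x$ and affine in $t$ on each space-time cell. Interpolate fluxes as affine in $x$ and constant in $t$. Give $\mu$ the density $\mu_j^n/\Delta t$. Then (2.2) holds with bounded defects, and a cutoff test function gives $\mu(S)\le M\ell$. Only the second inequality in (2.3) remains.

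### The splitting scheme

Put $\ell=h/\omega$, so that $\ell\le C(h+\varepsilon)\to0$. Following [Bo], define kinetic entropies near $\mathcal M^\pm(\bar u)$ by
$$H^\pm(\mathcal M^\pm(u))=\tfrac12\big(\eta(u)\pm q(u)/c_0\big).$$
Then $DH^\pm(\mathcal M^\pm(u))=D\eta(u)$. The Hessians $D^2\eta\,(D\mathcal M^\pm)^{-1}$ are positive definite because $c_0>|\lambda_i|$. Hence, for $u=g^++g^-$,
$$H(g):=H^+(g^+)+H^-(g^-)\ge\eta(u)+c|g-\mathcal M(u)|^2 .$$
By (1.2), $g^\pm$ stays in the convex hull of $\mathcal M^\pm(B_r)$. So these facts apply when $r$ is small.

The scheme conserves $u$ with flux $c_0(g_j^+-g_{j+1}^-)$. By convexity, $H(g)$ satisfies a cell balance with flux $c_0\big(H^+(g_j^+)-H^-(g^-_{j+1})\big)$ and dissipation
$$\mu_j^n\ge c\sum_\pm|g_j^{\pm,n}-g_{j\mp1}^{\pm,n}|^2+c\,\omega\,|\tilde g_j-\mathcal M(u_j^{n+1})|^2 .$$

Put $\mathsf N=(\ell\mu(MS))^{1/2}$. In $L^2$ of any fixed multiple of $S$, for $M$ large,
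$$\|g-\mathcal M(u)\|\le C\mathsf N,\qquad\|g_{j+1}-g_j\|\le C\sqrt\omega\,\mathsf N,\qquad\|g^{n+1}-\tilde g\|\le C\omega\,\mathsf N .$$
These give $\|e\|_{L^2(S)}\le C\mathsf N$.

To bound the oscillation, follow $g^\pm$ for $k\le C/\omega$ steps. The relaxation steps contribute at most $C\mathsf N$. The transport steps average over a binomial displacement with mean $\nu k$ and standard deviation at most $\sqrt k$. They therefore differ from a shift by $\lfloor\nu k\rfloor$ cells by at most $C(1+\sqrt k)\sqrt\omega\,\mathsf N\le C\mathsf N$.

Since $\mathcal M^\pm$ are bi-Lipschitz, $u$ changes by at most $C\mathsf N$ under each of the lattice translations $(k,\pm\lfloor\nu k\rfloor)$ and $(0,1)$. Every lattice vector of size $O(1/\omega)$ is a sum of a bounded number of these vectors and their negatives. Taking the forward steps first keeps us in $t\ge0$. So the $L^2$ oscillation of $u$ on $S$ is at most $C\mathsf N$, and the Cauchy–Schwarz inequality gives (2.3).

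### Strictly dissipative schemes

Take $\ell=h$. The defects and the oscillation are bounded by finitely many neighbouring differences, so (1.3) gives (2.3).

Lax–Friedrichs is (1.2) with $\nu=\omega=1$. By the inequality for $H$, one step dissipates at least $c|u_{j+1}-u_{j-1}|^2$. Two steps, on either of its two independent sublattices, therefore form a strictly dissipative scheme.

For Godunov's scheme, let $u^*_{j\pm1/2}$ be the interface states. Under the stated conditions, each of $u_j$ and $u^*_{j\pm1/2}$ occupies a fixed fraction of cell $j$ just before averaging. Strict convexity gives $\mu_j^n\ge c\sum_\pm|u^*_{j\pm1/2}-u_j^n|^2$, and (1.3) follows.

### Viscous approximations

For the diffusion matrix $B$, the usual entropy identity gives (2.2) with $e_2=0$, $|e|\le C\ell|u_x|$ and $\mu\ge c\ell|u_x|^2$.

The Navier–Stokes–Fourier system, with a constant $k>0$, is
$$\tau_t=\xi_x,\qquad\xi_t+p_x=\ell\Big(\frac{\xi_x}\tau\Big)_x,\qquad\Big(W+\frac{\xi^2}2\Big)_t+(p\xi)_x=\ell\Big(\frac{\xi\xi_x+k\Theta_x}\tau\Big)_x. \tag{7.1}$$
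Its entropy identity is
$$(-s)_t+\ell\Big(\frac{k\Theta_x}{\tau\Theta}\Big)_x=-\ell\Big(\frac{\xi_x^2}{\tau\Theta}+\frac{k\Theta_x^2}{\tau\Theta^2}\Big).$$
To control $\tau_x$ we use Kanel's device [Ka]. The function $\chi=\ell\tau_x/\tau$ satisfies $\chi_t=\xi_t+p_x$, and so
$$(\chi^2/2-\xi\chi)_t+\ell(\xi\xi_x/\tau)_x=\ell(\tau_xp_x+\xi_x^2)/\tau .$$
At fixed temperature, $\partial_\tau p=-\det D^2W/W_{ss}<0$. Adding a small positive multiple of this identity to the entropy identity gives (2.2) with
$$\mu\ge c\ell|u_x|^2,\qquad|e_1|+|e_3|\le C\ell|u_x|,\qquad|e_2|\le C(\ell|u_x|+\ell^2|u_x|^2),\qquad e_2\ge-C .$$

In both viscous cases, rescale to $\ell=1$. Put $\varphi=e^{-|x-x_0|}$ and $Y=\int\varphi\,(\eta(u)+e_2)\,dx$. Then
$$-C\le Y\le C+C\!\int\varphi\mu,\qquad Y'\le C-\tfrac12\!\int\varphi\mu .$$
Since $Y(0)$ is bounded, $Y$ stays bounded. Integrating over a unit time interval gives $\mu(S)\le M\ell$ in the original variables. The Poincaré and Cauchy–Schwarz inequalities give the rest of (2.3).

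Finally, $\ell u_x(0)$ is bounded and tends to zero in $L^1$. So the initial densities converge as required, and Theorem 2 applies. ∎
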